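\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{df}{Definition}[section]
\theoremstyle{definition}
\newtheorem{concl}{Conclusion}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}

\title{\textbf{Distinguished Langlands quotients and exceptional poles of Asai $L$-functions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K/F$ be a quadratic extension of $p$-adic fields, and $\pi$ an arbitrary irreducible representation of $GL(n,K)$. We prove that $\pi$ is $GL(n,F)$-distinguished if and only if the Asai integrals of its standard module have an exceptional pole at zero whose leading term descends to $\pi$. Thus every invariant linear form on an irreducible representation comes from Flicker's integral. We also obtain a necessary condition and a sufficient condition for distinction in terms of Langlands parameters. In the appendix, we describe the functor of $GL(n,F)$-coinvariants by means of sheaves on the space of parameters.
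\end{abstract}

\section*{Introduction}

Let $K/F$ be a quadratic extension of $p$-adic fields, with conjugation $\sigma$ and quadratic character $\eta_{K/F}$. A representation $\pi$ of $GL(n,K)$ is distinguished if it carries a non-zero $GL(n,F)$-invariant linear form. If $\pi$ is irreducible, this form is unique up to a scalar, and $\pi$ is isomorphic to $\pi^*=(\pi^{\sigma})^{\vee}$ \cite{F1}. Jacquet conjectured a converse, up to replacing distinction by $\eta_{K/F}$-distinction.

The positive results rest on the Asai $L$-function. A discrete series representation is distinguished exactly when this function has a pole at zero \cite{K,AKT}. Matringe extended this to generic representations, where the pole has to be exceptional \cite{M1}. The distinguished generic, unitary and ladder representations were then classified \cite{M3,M4,G1}. On the other hand, Jacquet's conjecture fails even for representations supported on one cuspidal line \cite{GMM}.

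An arbitrary irreducible $\pi$ is the quotient of a standard module $I(\pi)$ by its maximal submodule $I_0(\pi)$. Invariant forms on $I(\pi)$ are easy to produce. The difficulty is to know which one, if any, vanishes on $I_0(\pi)$. Our main result, Theorem \ref{main}, says that there is only one candidate:

\emph{An irreducible representation $\pi$ is distinguished if and only if $L_{As}(\pi,s)$ has an exceptional pole at zero whose leading term vanishes on $I_0(\pi)$. This leading term is then the invariant form of $\pi$.}

For generic $\pi$ one has $I_0(\pi)=0$, and this is the theorem of \cite{M1}, which we use in the proof.

In Section \ref{appl} we compare this criterion with Langlands parameters. If $\pi$ is distinguished, then $L_{As}(\pi,s)$ has a pole at zero of larger order than the Asai $L$-function of any other constituent of $I(\pi)$ (Theorem \ref{nec}). In the other direction, each irreducible component of a variety of commuting pairs $(x,y)$, with $x$ skew-adjoint and $y$ self-adjoint, gives a distinguished irreducible representation (Theorem \ref{suf}). This proves Jacquet's conjecture for families of representations which need not be generic, unitary or ladders.

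The proofs use the realization of Hecke algebras by sheaves \cite{CG,VV}. In the appendix (Section \ref{app}) we show that the $GL(n,F)$-coinvariants are determined by a recursion, which a certain cohomology group also satisfies. Such a description is in the spirit of \cite{BZSV}; see \cite{Sh} for the symplectic period. The deformation of zeta integrals is the method of Cogdell and Piatetski-Shapiro \cite{CP,M2}, and microlocal methods on spaces of $p$-adic parameters were developed in \cite{CFMMX}. The closest analogue of our main result that we know is due to Boisseau \cite{Bo}, who obtains Rankin--Selberg functionals on representations of Arthur type as residues of zeta integrals.

\section{Preliminaries}

Put $G_n=GL(n,K)$, $H_n=GL(n,F)$ and $\nu=|\det|_K$. We often write $H$ for $H_n$. Representations are smooth and complex, and $\times$ denotes normalized parabolic induction.

If $\rho$ is supercuspidal, $[a,b]_\rho$ is the essentially square-integrable quotient of $\rho\nu^a\times\rho\nu^{a+1}\times\dots\times\rho\nu^b$. When $\rho=\rho^*$, it is either distinguished or $\eta_{K/F}$-distinguished, and not both \cite{K,AKT}. We put $\varepsilon(\rho)=1$ or $-1$ accordingly. By \cite{AR,M2},
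\begin{equation}\label{St}
[-a,a]_\rho \text{ is distinguished}\iff \varepsilon(\rho)=(-1)^{2a}.
\end{equation}
We give $\varepsilon$ the value $\varepsilon(\rho)$ on all of $\rho\nu^{\mathbb Z/2}$, and the value $1$ on the remaining supercuspidals.

\subsection{Asai integrals of standard modules}

Let $\pi$ be irreducible, with standard module $I(\pi)=\delta_1\times\dots\times\delta_r$. It occurs once in $I(\pi)$, as the quotient by the maximal submodule $I_0(\pi)$. The socle of $I(\pi)$ is its generic constituent, and $I(\pi)$ is isomorphic to its Whittaker model \cite{JS}. We take this model with respect to a character of $K$ trivial on $F$.

We call $\pi$ \emph{conjugate-orthogonal} if there is an involution $\iota$ of $\{1,\dots,r\}$ such that $\delta_{\iota(i)}=\delta_i^*$ for all $i$, and $\delta_i$ is distinguished when $\iota(i)=i$. A generic irreducible representation is distinguished if and only if it is conjugate-orthogonal \cite{M3}.

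For $W\in I(\pi)$ and $\phi\in C_c^\infty(F^n)$, Flicker's integral \cite{F2} is
$$\Psi(W,\phi,s)=\int_{N_n(F)\backslash H_n}W(h)\,\phi((0,\dots,0,1)h)\,|\det h|_F^s\,dh ,$$
where $N_n$ is the upper unipotent subgroup. These integrals span a fractional ideal of $\C[q_F^{\pm s}]$, generated by an Euler factor $L_{As}(\pi,s)$. This factor is the Asai $L$-function of the Langlands parameter of $\pi$ (\cite{M2,M3}, see \cite[\S3]{AM}). Let $L_0(\pi,s)$ be the Euler factor defined in the same way with $W\in I_0(\pi)$, and put $L_0(\pi,s)=1$ if $I_0(\pi)=0$. It divides $L_{As}(\pi,s)$.

\begin{df}
We say that $L_{As}(\pi,s)$ has an exceptional pole at zero if there is a linear form $B_\pi$ on $I(\pi)$ such that
$$\big(\Psi(W,\phi,s)/L_{As}(\pi,s)\big)_{s=0}=B_\pi(W)\,\phi(0)\qquad\text{for all }W,\phi .$$
\end{df}

The form $B_\pi$ is then non-zero and $H$-invariant. Zero is indeed a pole, because $\Psi(W,\phi,s)=1$ for some $W$ and some $\phi$ with $\phi(0)=0$.

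\begin{thm}[\cite{M1}]\label{gen}
A generic irreducible representation is distinguished if and only if its Asai $L$-function has an exceptional pole at zero.
\end{thm}

For $u\in\C^r$ put $I_u=\delta_1\nu^{u_1}\times\dots\times\delta_r\nu^{u_r}$. Let $W_{f,u}$ be the Jacquet integral of a flat section $f$.

\begin{prop}[\cite{M2,M3}]\label{poly}
The quotient of $\Psi(W_{f,u},\phi,s)$ by
$$\prod_iL_{As}(\delta_i,s+2u_i)\prod_{i<j}L(\delta_i\times\delta_j^\sigma,s+u_i+u_j)$$
is holomorphic in $(u,s)$.
\end{prop}

\subsection{Hecke algebras and sheaves}\label{hecke}

Fix a cuspidal support $d=\sum d_\rho\,\rho$, and put $m=\sum d_\rho$. We call supercuspidal representations \emph{letters}, and orderings $w=(w_1,\dots,w_m)$ of $d$ \emph{words}. The letters $\rho$ and $\rho\nu^{\pm1}$ are \emph{adjacent}. Let $P_w=w_1\nu^{t_1}\times\dots\times w_m\nu^{t_m}$ be the formal family over $\C[[t_1,\dots,t_m]]$. Then $P=\bigoplus_wP_w$ is a pro-projective generator of the category of finite length representations with support $d$. Put
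$$A_d=\mathrm{End}(P),\qquad E(\tau)=\Hom(P,\tau)^*.$$
The functor $E$ is an anti-equivalence onto the finite-dimensional $A_d$-modules.

The algebra $A_d$ is the completed quiver Hecke algebra of type $A$, and parabolic induction corresponds to concatenation of words (\cite{BuK,L1,BrK,R}, see \cite{G2}). We use the following standard facts.

\begin{itemize}
\item[(A1)] $A_d$ is generated by the idempotents $e(w)$, the power series in the $t_j$, and elements $\partial_j$ which exchange the letters $w_j$ and $w_{j+1}$. On $e(w)$ one has $\partial_jt_j-t_{j+1}\partial_j=\pm1$ if these letters are equal, $\partial_j^2=\pm(t_j-t_{j+1})$ if they are adjacent, and $\partial_j^2=1$ otherwise.
\item[(A2)] $A_d$ is finite over its centre $Z_d$, the ring of symmetric power series in the pairs $(w_j,t_j)$. It is a matrix algebra of size $m!$ near each point of $\mathrm{Spec}\,Z_d$ at which no two adjacent letters have the same coordinate.
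\item[(A3)] $A_d/A_dt_1A_d$ is finite-dimensional \cite[Lemma 2.1]{BrK}.
\end{itemize}

Let $V=\bigoplus V_\rho$ with $\dim V_\rho=d_\rho$, and let $\Gamma=\prod GL(V_\rho)$, with Lie algebra $\mathfrak g$. Let $X$ be the space of endomorphisms $x$ with $xV_{\rho\nu}\subset V_\rho$ for all $\rho$. The $\Gamma$-orbits $O_\pi$ in $X$ are indexed by the irreducible $\pi$ with support $d$: the graded Jordan blocks of $x\in O_\pi$ are the segments of the $\delta_i$.

Consider the pairs formed by $x\in X$ and an $x$-stable graded flag $0=V^0\subset\dots\subset V^m=V$ with $V^j/V^{j-1}$ of degree $w_j$. Let $\cL_w$ be the direct image on $X$ of the constant sheaf on this variety, and put $\cL=\bigoplus\cL_w$. The following is known (\cite{L2,VV}, \cite[Chapter 8]{CG}, \cite{Kat}).

\begin{itemize}
\item[(S1)] $\cL$ is a sum of shifts of the intersection complexes $\IC_O$ of all the orbits. Its stalks and costalks are in even degrees.
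\item[(S2)] $A_d$ is the completion of $\Ext_\Gamma^*(\cL,\cL)$, compatibly with concatenation, and $t_j=c_1(V^j/V^{j-1})$.
\item[(S3)] $E(\pi)$ is the multiplicity space of $\IC_{O_\pi}$ in $\cL$, and $E(I(\pi))\simeq H^*(\cL_x)$ for $x\in O_\pi$.
\end{itemize}

Call $d$ \emph{admissible} if $d_{\rho^*}=d_\rho$ for all $\rho$, and $d_\rho$ is even when $\rho=\rho^*$ and $\varepsilon(\rho)=-1$. In this case $V$ has a non-degenerate bilinear form, unique up to $\Gamma$, which pairs $V_\rho$ with $V_{\rho^*}$ and is $\varepsilon(\rho)$-symmetric there. Let $\dagger$ be the adjunction and $\theta(a)=-a^\dagger$. Write $\Gamma^\theta$ for the group of isometries, and $i:X^\theta\to X$ for the inclusion of the skew-adjoint elements.

By (\ref{St}) and the classification of skew-adjoint nilpotent maps, $O_\pi$ meets $X^\theta$ exactly when $\pi$ is conjugate-orthogonal. The intersection $O_\pi^\theta$ is then a single $\Gamma^\theta$-orbit, since a self-adjoint automorphism of $(V,x)$ has a square root which is a polynomial in it.

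For an equivariant complex $\cK$ on $X$, put $M'(\cK)=H^*_{\Gamma^\theta}(X^\theta,i^!\cK)$. Let $M'_d$ be the completion of $M'(\cL)$, which is an $A_d$-module. Put $M_d'=0$ if $d$ is not admissible. The following is proved in the appendix.

\begin{thm}\label{bridge}
For $\tau$ of finite length with support $d$, there is a natural isomorphism $$\Hom_H(\tau,\C)\simeq\Hom_{A_d}(M'_d,E(\tau)).$$
\end{thm}

\section{Exceptional poles and Langlands quotients}

We attach two invariant forms to the standard module of a conjugate-orthogonal $\pi$, one analytic and one geometric, and show that they are proportional. Fix $\iota$ as in the definition, and put $\mathfrak a=\{u\in\C^r: u_{\iota(i)}=-u_i\}$. For $u$ in a dense open subset of $\mathfrak a$, the representation $I_u$ is irreducible, generic and distinguished.

\begin{prop}\label{ana}
If $\pi$ is conjugate-orthogonal, then $L_{As}(\pi,s)$ has an exceptional pole at zero. Moreover $B_\pi$ is the value at $u=0$ of a holomorphic family of invariant forms $B_u$ on $I_u$, for $u\in\mathfrak a$.
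\end{prop}

\begin{proof}
Evaluate the quotient of Proposition \ref{poly} at $s=0$. For general $u\in\mathfrak a$ its denominator is $L_{As}(I_u,s)$, so by Theorem \ref{gen} the value is zero when $\phi(0)=0$. By continuity it has the form $B_u(f)\phi(0)$ for every $u\in\mathfrak a$. At $u=0$ the denominator is $L_{As}(\pi,s)$.
\end{proof}

For the geometric form we need generators of $M'_d$. Near $O^\theta$, the complex $i^!\IC_O$ is a shift of the constant sheaf on $O^\theta$.

\begin{LM}\label{gens}
For each orbit $O$ meeting $X^\theta$, the section $1$ on $O^\theta$ extends to a homogeneous class $v_O\in M'(\IC_O)$. If $\cK$ is a sum of shifted intersection complexes, the classes of $M'(\cK)$ supported on a closed union of orbits $C$ are the elements of $\sum_{O\subset C}\Ext^*_\Gamma(\IC_O,\cK)\,v_O$.
\end{LM}

\begin{proof}
Filter by orbits. By (S1), the long exact sequences for $M'$ and for $\Ext_\Gamma$ break into short ones. Hence $v_O$ exists. For $x\in O^\theta$, with inclusion $i_x$ into $X$, the graded piece of $M'(\cK)$ at $O$ is $H^*_{\Gamma_x^\theta}(i_x^!\cK)$, and $\Ext^*_\Gamma(\IC_O,\cK)$ maps onto $H^*_{\Gamma_x}(i_x^!\cK)$.

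On reductive parts, $\Gamma_x^\theta\subset\Gamma_x$ is a product of inclusions $O_a\subset GL_a$, $Sp_a\subset GL_a$ and $GL_a\subset GL_a\times GL_a$. So $H^*(B\Gamma_x)\to H^*(B\Gamma_x^\theta)$ is onto. By parity, so is $H^*_{\Gamma_x}(i_x^!\cK)\to H^*_{\Gamma_x^\theta}(i_x^!\cK)$. Thus $v_O$ generates the graded piece at $O$.
\end{proof}

Choose $x\in O_\pi^\theta$ whose Jordan blocks are paired according to $\iota$. Scaling these blocks defines a torus $T\subset\Gamma_x^\theta$ with Lie algebra $\mathfrak a$. Choose a complement of $[\mathfrak g,x]$ in $X$ which is stable under $T$ and $\theta$. In its translate by $x$, take a stable open neighbourhood $Y$ of $x$ which is transverse to the orbits and meets $O_\pi$ only at $x$. Let $j:Y^\theta\to Y$ be the inclusion.

The maps $[Y/T]\to[X/\Gamma]$ and $[Y^\theta/T]\to[X^\theta/\Gamma^\theta]$ are smooth. Hence $(i^!\cK)|_{Y^\theta}$ is naturally a shift of $j^!(\cK|_Y)$. Taking the stalk at $x$ and forgetting supports gives a map
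\begin{equation}\label{c}
c_T:\ M'(\cK)\longrightarrow H_T^*\big(j^!(\cK|_Y)_x\big)\longrightarrow H^*_T(\cK_x),
\end{equation}
natural in $\cK$. Let $c$ be its non-equivariant version. By (S3) and Theorem \ref{bridge}, the map $c:M_d'\to H^*(\cL_x)$ is an invariant form on $I(\pi)$. It is non-zero, since $\IC_{O_\pi}|_Y$ is supported at $x$, so that $c(v_{O_\pi})=1$.

\begin{LM}\label{crit}
An irreducible $\pi$ is distinguished if and only if it is conjugate-orthogonal and $c(v_O)=0$ for all $O\neq O_\pi$. In that case the form $c$ factors through $\pi$.
\end{LM}

\begin{proof}
Since $\pi$ occurs once in $I(\pi)$, the element $c(v_{O_\pi})$ lies in the socle $E(\pi)$ of $H^*(\cL_x)$. If $c$ kills the other generators, its image is therefore $E(\pi)$, and $c$ is an invariant form on $\pi$.

Conversely, let $\lambda:M'_d\to E(\pi)$ be non-zero. By (S3) it kills $v_O$ for $O\ne O_\pi$. So $O_\pi$ meets $X^\theta$, and $\lambda(v_{O_\pi})\neq0$. Suppose that $c(v_O)\ne0$ for some $O\neq O_\pi$. By parity, $\Ext^*_\Gamma(\IC_O,\IC_{O_\pi})$ maps onto the dual of $H^*((\IC_O)_x)$. Hence $c(bv_O)=1$ for some homogeneous $b$. Then $bv_O$ has the same degree as $v_{O_\pi}$, and restricts to $1$ on $O_\pi^\theta$. Thus $v_{O_\pi}-bv_O$ is supported on smaller orbits. By Lemma \ref{gens} it is killed by $\lambda$, so $\lambda(v_{O_\pi})=0$, a contradiction.
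\end{proof}

\begin{prop}\label{comp}
If $\pi$ is conjugate-orthogonal, the forms $c$ and $B_\pi$ are proportional.
\end{prop}

\begin{proof}
Let $\cO$ be the completed local ring of $\mathfrak a$ at $0$, and $\widehat I$ the formal family $(I_u)$. Put
$$J=\Hom_\cO(\Hom(P,\widehat I),\cO),\qquad J'=H^*_T(\cL_x)\otimes_{\C[\mathfrak a]}\cO .$$
Both are $A_d$-modules which are free over $\cO$, with special fibre $E(I(\pi))$. We first show that $J\simeq J'$.

Let $(\C^*)^r$ scale the Jordan blocks of $x$ independently. The $x$-stable graded flags which it fixes correspond to the shuffles of the $r$ segments. By the localization theorem, the joint eigenvalues of the $t_j$ on $e(w)J'$ are given by the shuffles which spell $w$, a letter from $\delta_i$ having eigenvalue $u_i$. The geometric lemma gives the same eigenvalues on $e(w)J$. These data determine composition factors. The generic fibre of $J$ is absolutely simple, so the two generic fibres are isomorphic.

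Let $e\in A_d$ be a primitive idempotent attached to $\pi$. As $\pi$ is the head of $I(\pi)$ and has multiplicity one, the $\cO$-duals of $J$ and $J'$ are generated by their $e$-components, which are free of rank one. Scale the isomorphism of generic fibres so that it identifies these components. It then gives $J\simeq J'$.

Theorem \ref{bridge}, applied to the finite length quotients of $\widehat I$, identifies $\Hom_{A_d}(M'_d,J)$ with the module of formal families of invariant forms. This module has rank at most one. Indeed, the coinvariants of the algebraic family $(I_u)$ are finitely generated over its base (see the proof of Proposition \ref{sys}), and their general fibre has dimension one by \cite{F1}. So $(B_u)$ and $c_T$ are proportional over $\Frac(\cO)$. Each is non-zero at $u=0$, hence takes a unit value on some vector. The ratio and its inverse therefore lie in $\cO$, and we may put $u=0$.
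\end{proof}

\begin{thm}\label{main}
For any irreducible representation $\pi$ of $G_n$, the following are equivalent.
\begin{itemize}
\item[i)] $\pi$ is distinguished.
\item[ii)] $L_{As}(\pi,s)$ has an exceptional pole at zero, and $B_\pi$ vanishes on $I_0(\pi)$.
\item[iii)] $\pi$ is conjugate-orthogonal, and $L_{As}(\pi,s)/L_0(\pi,s)$ has a pole at zero.
\end{itemize}
When they hold, $\Hom_H(\pi,\C)$ is spanned by
$$\boxed{\,W\longmapsto\lim_{s\to0}\Psi(W,\phi,s)/L_{As}(\pi,s)\,}$$
for any $\phi$ with $\phi(0)\neq0$.
\end{thm}

\begin{proof}
Suppose i). By Lemma \ref{crit}, $\pi$ is conjugate-orthogonal and $c$ vanishes on $I_0(\pi)$. By Propositions \ref{ana} and \ref{comp}, the form $B_\pi$ exists and also vanishes on $I_0(\pi)$. So no integral with $W\in I_0(\pi)$ attains the order of the pole of $L_{As}(\pi,s)$ at zero, which gives iii). Next, iii) implies ii) by Proposition \ref{ana}. Under ii), $B_\pi$ is a non-zero invariant form on $\pi$.
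\end{proof}

Twisting by $\nu^{s_0/2}$ gives the corresponding statement for $|\ |_F^{-s_0}$-distinction and exceptional poles at $s_0$.

\section{Distinction and Langlands parameters}\label{appl}

\subsection{A necessary condition}

Let $o(\pi)$ be the order of the pole of $L_{As}(\pi,s)$ at zero. It can be read from the Langlands parameter of $\pi$.

\begin{thm}\label{nec}
If an irreducible $\pi$ is distinguished, then it is conjugate-orthogonal, and
$$\boxed{\,o(\pi')<o(\pi)\ \text{ for every constituent }\pi'\ne\pi\text{ of }I(\pi).\,}$$
The converse holds whenever $I_0(\pi)$ is a sum of standard modules.
\end{thm}

\begin{proof}
For such a $\pi'$, the orbit $O_\pi$ lies in the closure of $O_{\pi'}$, by (S3). Take $x'\in O_{\pi'}$ close to $x\in O_\pi$. The generization map $H^*(\cL_x)\to H^*(\cL_{x'})$ is $A_d$-linear. It is bijective on the summands given by the constant sheaf of $X$, which correspond to the generic constituent. So it defines a map $I(\pi')\to I(\pi)$ which is non-zero on the socle, hence injective. Its image is proper, and so lies in $I_0(\pi)$.

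It follows that the Asai integrals of $I(\pi')$ are among those of $I_0(\pi)$, and that $L_{As}(\pi',s)$ divides $L_0(\pi,s)$. If $I_0(\pi)$ is a sum of standard modules, then $L_0(\pi,s)$ is the least common multiple of the $L_{As}(\pi',s)$. Both assertions now follow from Theorem \ref{main}.
\end{proof}

Ladder representations satisfy the last hypothesis \cite{LM}. For them this is a reformulation of Gurevich's classification \cite{G1}.

\subsection{A sufficient condition}

The trace pairing identifies $X^*$ with the space of $y$ such that $yV_\rho\subset V_{\rho\nu}$ for all $\rho$. The union of the conormal bundles of the orbits is Lusztig's variety $\Lambda=\{(x,y):xy=yx\}$. For admissible $d$ we put
$$\Sigma=\{(x,y)\in\Lambda:\ x^\dagger=-x,\ y^\dagger=y\},\qquad \Sigma_\pi=\{(x,y)\in\Sigma:\ x\in O_\pi\}.$$
Thus $\Sigma$ is the intersection of $\Lambda$ with the conormal bundle of $X^\theta$.

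\begin{thm}\label{suf}
If $\Sigma_\pi$ contains a non-empty open subset of $\Sigma$, then $\pi$ is distinguished. In other words, the general point of each irreducible component of $\Sigma$ lies over the parameter of a distinguished irreducible representation.
\end{thm}

\begin{proof}
Keep the notation of (\ref{c}). Since $O_\pi^\theta$ is one orbit, there is a $y$ such that $(x,y)$ is interior to $\Sigma_\pi$. Let $O\neq O_\pi$, and put $\cK=\IC_O|_Y[-\dim O_\pi]$. This is a perverse sheaf with $H^a(\cK_x)=0$ for $a\geq0$. By Lemma \ref{crit}, it is enough to show that the map
\begin{equation}\label{map}
H^a((j^!\cK)_x)\longrightarrow H^a(\cK_x)
\end{equation}
is zero for $a<0$.

Let $\mu$ be the microlocalization of $\cK$ along $Y^\theta$. It is a complex on the conormal bundle $T^*_{Y^\theta}Y$. Let $\Phi$ be the fibre of this bundle at $x$. We use three properties from \cite{KS} (Theorem 4.3.2, Corollary 5.4.10 and Proposition 10.3.19).
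\begin{itemize}
\item For $\xi\in\Phi$, the group $H^a(\mu_\xi)$ is a direct limit of groups $H^a_C(\cK)_x$, over closed sets $C$ among which is $Y^\theta$. So (\ref{map}) factors through $H^a(\mu_\xi)$.
\item The support of $\mu$ lies in the singular support of $\cK$.
\item The complex $\mu[\dim\Phi]$ is perverse.
\end{itemize}

By transversality, a covector $(x',\xi')$ in the singular support of $\cK$ extends uniquely to a point $(x',y')$ of $\Lambda$. This point lies in $\Sigma$ if $(x',\xi')\in T^*_{Y^\theta}Y$, by uniqueness. The extension is continuous for $x'$ near $x$: if $\mathfrak c$ is a complement of $\mathrm{Lie}\,\Gamma_x$ in $\mathfrak g$, then $y'$ is the extension of $\xi'$ which vanishes on $[\mathfrak c,x']$.

Now $(x,y)$ is interior to $\Sigma_\pi$, and $Y\cap O_\pi=\{x\}$. Hence, near the restriction of $(x,y)$ to $Y$, the complex $\mu$ is supported on $\Phi$. By perversity, $\mu_\xi$ is concentrated in degree $0$ for a general $\xi\in\Phi$ in this neighbourhood. So (\ref{map}) is zero for $a\neq0$.
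\end{proof}

We deduce two forms of Jacquet's conjecture. Let $\chi$ be a character of $K^*$ extending $\eta_{K/F}$. Twisting by $\chi$ exchanges distinction and $\eta_{K/F}$-distinction, and changes the sign of $\varepsilon$ on the cuspidal lines stable under $*$.

\begin{cor}
Suppose that $\pi=\pi^*$, and that there is a pair $(x,y)$ with $x\in O_\pi$ whose $\Gamma$-orbit is open in $\Lambda$. If the graded module $(V,x,y)$ is indecomposable, then $\pi$ is distinguished or $\eta_{K/F}$-distinguished.
\end{cor}

\begin{proof}
The support lies on one cuspidal line. The conormal bundle of $O_\pi$ is irreducible, so it has at most one open orbit. Hence $(V,x,y)$ is isomorphic to $(V^*,-{}^tx,{}^ty)$, graded through $\rho\mapsto\rho^*$. This gives a non-degenerate form for which $x$ is skew-adjoint and $y$ is self-adjoint. The endomorphism ring of $(V,x,y)$ is local, so the symmetric or the alternating part of this form is non-degenerate. After twisting by $\chi$ if necessary, the orbit of $(x,y)$ meets $\Sigma$, and Theorem \ref{suf} applies.
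\end{proof}

\begin{cor}\label{expl}
Let $\pi=\pi^*$ be supported on one cuspidal line, and write $\delta_i=[a_i,b_i]_\rho$ with $\rho=\rho^*$. Put $\kappa=(-1)^{2b_i}\varepsilon(\rho)$, which does not depend on $i$.
\begin{itemize}
\item[a)] Suppose that $a_i+b_i\ne0$ for all $i$. Then $\pi$ is distinguished if $\kappa=-1$, and $\eta_{K/F}$-distinguished if $\kappa=1$.
\item[b)] Suppose that the $b_i$ are integers, and that $a_i+b_i=0$ whenever $a_i\le0\le b_i$. Then $\pi$ is distinguished if $\kappa=1$, and $\eta_{K/F}$-distinguished if $\kappa=-1$.
\end{itemize}
\end{cor}

\begin{proof}
By twisting, we may assume $\kappa=-1$ in a) and $\kappa=1$ in b). Then $\pi$ is conjugate-orthogonal.

For any conjugate-orthogonal $\pi$ with support $d$, the variety $\Sigma_\pi$ is a vector bundle over $O_\pi^\theta$ with fibre $(X^\theta+[\mathfrak g,x])^\perp$. Up to a constant depending on $d$, its dimension is therefore the trace of $\dagger$ on $\mathrm{End}(V,x)$. This is the trace of $\varepsilon(\rho)$ times transposition on the $x$-invariant graded bilinear forms on $V$. Only the forms on a single Jordan block contribute. The block $[a,b]_\rho$ carries such a form exactly when it has $[-b,b]_\rho$ as a quotient, that is when $a+b\le0\le b$, and it then contributes $\kappa$. So
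$$\dim\Sigma_\pi=\mathrm{const}+\frac\kappa2\Big(\#\{i:a_i\le0\le b_i\}+\#\{i:a_i+b_i=0\}\Big).$$
The first number is $d_\rho$ if the $b_i$ are integers, and the rank of $x$ on $V_{\rho\nu^{1/2}}$ otherwise. It cannot decrease on passing to a larger orbit. The second is zero in case a), and has its largest possible value $d_\rho$ in case b). Hence $\dim\Sigma_{\pi'}\le\dim\Sigma_\pi$ whenever $O_\pi\subset\overline{O}_{\pi'}$. So $\Sigma_\pi$ is not contained in the closure of the other strata, and Theorem \ref{suf} applies.
\end{proof}

For example, the representation of $G_8$ with $\rho=1$ and segments $[1,2]$, $[0,0]$, $[-1,1]$, $[-2,-1]$ is distinguished. This is Leclerc's representation \cite{Le}, for which $\pi\times\pi$ is reducible.

\begin{concl}
Theorem \ref{main} characterizes all distinguished irreducible representations by exceptional poles, and gives their invariant forms. In terms of parameters alone, Theorems \ref{nec} and \ref{suf} bound the set of these representations from both sides. We do not claim that either bound is exact in general, and we do not obtain a closed combinatorial description of this set.
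\end{concl}

\section{Appendix. The module of coinvariants}\label{app}

Let $M_d$ be the limit of the $H$-coinvariants of the finite length quotients of $P$. It is an $A_d$-module. Coinvariants are right exact, so $\tau_H=\Hom(P,\tau)\otimes_{A_d}M_d$. Theorem \ref{bridge} thus amounts to an isomorphism $M_d\simeq M'_d$. We show that both families satisfy a recursion which determines them.

\subsection{The recursion}

Write $\circ$ for induction of modules along concatenation. Write $\C[[z]]_\rho$ for the free module of rank one over $A_\rho$, and $e_\rho$ for the sum of the $e(w)$ with $w_1=\rho$. A module whose index has a negative coefficient is understood to be zero.

\begin{df}
A \emph{system} is a family $(N_d)$ of finitely generated $A_d$-modules, with $N_0=\C$, which satisfies the following. For each letter $\rho$ of $d$, there is an exact sequence of modules over $\C[[t_1]]$ and $A_{d-\rho}$
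\begin{equation}\label{rec}
0\to S_\rho\to e_\rho N_d\to Q_\rho\to0,\qquad S_\rho=N_{d-\rho-\rho^*}\circ\C[[z]]_{\rho^*}.
\end{equation}
Here $Q_\rho=N_{d-\rho}$ if $\rho$ is distinguished and $Q_\rho=0$ otherwise, and $t_1$ acts by $-z$ on $S_\rho$ and by $0$ on $Q_\rho$. We also require the mirror sequence for the last letter, with $t_m$ and $\C[[z]]_{\rho^*}\circ N_{d-\rho-\rho^*}$.
\end{df}

\begin{prop}\label{sys}
The families $(M_d)$ and $(M'_d)$ are systems.
\end{prop}

\begin{proof}
We treat the first letter, the last being similar.

\emph{The family $(M_d)$.} Let $\rho$ be a supercuspidal representation of $G_a$. Its universal unramified twist $\tilde\rho$ is projective. So is a product $\tau$ of such twists, which is a representation of some $G_b$. The $H$-orbits of subspaces $U\subset K^{a+b}$ of dimension $a$ are indexed by $l=\dim(U\cap\sigma U)$. They give a filtration of $\tilde\rho\times\tau$. The homology of its $l$-th piece is that of the normalized Jacquet module
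$$r_{(l,a-l)}(\tilde\rho)\otimes r_{(a-l,b-a+l)}(\tau)$$
under $H_l\times\{(g,\sigma g):g\in G_{a-l}\}\times H_{b-a+l}$, because the modulus characters cancel \cite{M3,O}.

The pieces with $0<l<a$ have no homology, by cuspidality. The closed piece $l=a$ has no higher homology, since projective representations remain projective on closed subgroups. We obtain the exact sequence
$$0\to\big(\tilde\rho\otimes r_{(a,b-a)}(\tau)\big)_{G_a\times H_{b-a}}\to(\tilde\rho\times\tau)_H\to\tilde\rho_{H_a}\otimes\tau_{H_b}\to0 .$$
By induction, these coinvariants are finitely generated over the ring of twisting parameters. So the sequence remains exact after completion.

The completion of $\tilde\rho_{H_a}$ at $\rho$ is zero unless $\rho$ is distinguished. In that case it is $\C$, by multiplicity one and the action of $F^*$. This gives $Q_\rho$. By second adjointness, $r_{(a,b-a)}$ is right adjoint to $\rho'\otimes\tau'\mapsto\tau'\times\rho'$. Since $(\rho\nu^t)^*=\rho^*\nu^{-t}$, the left term gives $S_\rho$.

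\emph{The family $(M'_d)$.} We may assume $d$ admissible, as otherwise all three terms vanish. Let $\mathcal X_d=[X/\Gamma]$ and $\mathcal X_d^\theta=[X^\theta/\Gamma^\theta]$, and put $d'=d-\rho-\rho^*$. We ignore even shifts. Let $\mathcal Z$ be the stack of objects of $\mathcal X^\theta_d$ with a line $\ell\subset V_\rho$ killed by $x$. Let $g:\mathcal Z\to\mathcal X_{d-\rho}$ be given by $V/\ell$. Proper base change gives
$$M'(\cL_{\rho w})=H^*(\mathcal Z,g^!\cL_w).$$

The open substack where $\ell$ is not isotropic is empty unless $\rho$ is distinguished. In that case $V=\ell\oplus\ell^\perp$ identifies it with $BO_1\times\mathcal X^\theta_{d-\rho}$, and it contributes $Q_\rho$.

On the closed complement, $V/\ell$ is an extension of $\ell^*$ by the object $\ell^\perp/\ell$ of $\mathcal X^\theta_{d'}$. The map to the stack of such extensions is an affine bundle stack, so it does not change cohomology. Let $\mathcal X_{d'}\times\mathcal X_{\rho^*}\xleftarrow{q}\mathcal E\xrightarrow{p}\mathcal X_{d-\rho}$ be the stack of all extensions. By base change, the closed part contributes $(M'\otimes H^*)(q_*p^!\cL_w)$.

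The functor $q_*p^!$ is right adjoint to the convolution $p_*q^*$. It sends $\cL_w$ to a sum of even shifts of sheaves $\cL_{w'}\boxtimes\cL_{\rho^*}$ \cite{L2}. So this contribution is the induced module $S_\rho$, with $z=c_1(\ell^*)=-t_1$. Both contributions are in even degrees, and the long exact sequence gives (\ref{rec}).
\end{proof}

\subsection{Uniqueness of the solution}

In any system, $N_d=0$ unless $d$ is admissible, by induction. Write an admissible $d$ as a list of $m$ \emph{slots}, each being a letter with a coordinate. There are $2k$ \emph{moving} slots $(\tau_a,z_a)$ and $(\tau_a^*,-z_a)$, for $1\le a\le k$. There is one \emph{fixed} slot $(\rho,0)$ for each distinguished $\rho$ with $d_\rho$ odd.

Let $R=R_d$ be the image of $Z_d$ in $\tilde R=\C[[z_1,\dots,z_k]]$. It is the ring of invariants of a product of reflection groups of types $A$ and $B$, hence a power series ring. For $d'=d-\rho-\rho^*$, the ring $R_{d'}[[z]]$ is finite over $R$ and generated by $z$. Its $R$-embeddings into $\tilde R$ correspond to the moving slots with letter $\rho$. For distinguished $\rho$, one has $R_{d-\rho}=R$ if $d_\rho$ is odd. If $d_\rho$ is even, then $R_{d-\rho}=R_{d'}=R/\fp_\rho$, where $\fp_\rho$ is generated by $\prod_{\tau_a=\rho}z_a^2$.

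\begin{LM}\label{t1}
A finitely generated $A_d$-module killed by $t_1$ has finite length. It is killed by $e(w)$ whenever $w_1=w_2$.
\end{LM}

\begin{proof}
The first assertion is (A3). If $w_1=w_2$, then by (A1) $t_2$ is surjective on the $w$-component, and Nakayama's lemma applies.
\end{proof}

\begin{LM}\label{tf}
In any system, for admissible $d$, the module $N_d$ is torsion-free of rank $m!$ over $R$.
\end{LM}

\begin{proof}
By induction, a non-zero $S_\rho$ is torsion-free of rank $(m-1)!$ over $R_{d'}[[z]]$, and a non-zero $Q_\rho$ is torsion-free of that rank over $R_{d-\rho}$. The kernel of $Z_d\to R$ kills both. It therefore sends $e_\rho N_d$ into the part of $S_\rho$ killed by $t_1$, which is zero. So $N_d$ is an $R$-module, and each slot contributes $(m-1)!$ to its rank.

The torsion submodule meets each $S_\rho$ trivially. So it is killed by $t_1$, has finite length, and embeds in $\bigoplus Q_\rho$. It can be non-zero only if $k=1$ and $d_\rho=2$ for some distinguished $\rho$. In that case $d$ has no adjacent letters, and a non-zero module has a non-zero component at every word. Lemma \ref{t1} excludes this.
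\end{proof}

\begin{prop}\label{uniq}
Two systems $(N_d)$ and $(N_d')$ which are isomorphic for the supports $\rho\nu^{1/2}+\rho\nu^{-1/2}$, with $\rho=\rho^*$, are isomorphic for every $d$.
\end{prop}

\begin{proof}
We use induction on $m$. By Lemma \ref{tf} and (A2), $N=N_d$ and $N'=N'_d$ are lattices in the same absolutely simple module $U$ over $\Frac(R)$. Over $\Frac(\tilde R)$, this module has a basis of joint eigenvectors of the $e(w)$ and the $t_j$, indexed by the orderings of the slots.

Let $U^\rho=t_1e_\rho U$ be the part where the first slot is moving and has letter $\rho$. Both $S_\rho$ and $S_\rho'$ are lattices in $U^\rho$, and they are isomorphic by induction. By (A2) for $d-\rho$,
$$S_\rho=\gamma_\rho S'_\rho\qquad\text{with }\gamma_\rho\in\Frac(R_{d'}[[z]])^*.$$
The operator $\gamma_\rho$ is a polynomial in $t_1$ over $\Frac(R)$. Its eigenvalue $\gamma(s)$ on an ordering depends only on the first slot $s$. The mirror sequence gives in the same way eigenvalues $\bar\gamma(s)$ which depend only on the last slot.

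\medskip\noindent\textbf{1) The case $k\le1$.}
If $d$ has no adjacent letters, then $A_d$ is a matrix algebra and $R$ is principal, so $N\simeq N'$. Otherwise $R=\C[[z_1]]$ and $d$ is multiplicity-free. Apart from fixed slots adjacent to no other, $d$ is either $\rho\nu^{1/2}+\rho\nu^{-1/2}$ or $\rho\nu+\rho+\rho\nu^{-1}$. Write $e(w)N=z_1^{h(w)}e(w)N'$. We must show that $h$ is constant.

By (A1), $h$ is unchanged when two consecutive non-adjacent letters are exchanged. If there is an additional fixed letter, move it to the first place; then (\ref{rec}) and induction show that $h$ is constant. If there is none, the first support is covered by the hypothesis.

For the second, write the letters $+,0,-$. The existence of $\gamma$ and $\bar\gamma$ shows that $h$ is constant on the words which begin with $+$, on those which begin with $-$, and likewise on those which end with either. Hence $h$ is constant along the chain
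$$(0,+,-),\ (+,0,-),\ (+,-,0),\ (-,+,0),\ (-,0,+),\ (0,-,+).$$

From now on $k\ge2$. By Lemma \ref{t1}, the $S_\rho$ generate a submodule of finite colength in $N$. So they generate $N$ at every prime of height one. The same holds for $N'$.

\medskip\noindent\textbf{2) The lattices are homothetic at each prime $\fp$ of height one.}
Let $\fP$ be a prime of $\tilde R$ above $\fp$. If no two slots with adjacent letters have coordinates congruent modulo $\fP$, the claim follows from (A2). This covers the reflection hyperplanes, and in particular the primes $\fp_\rho$.

In the remaining case $\fP/\fp$ is unramified, and each $Q_{\rho,\fp}$ is torsion-free over $R_\fp$. So $S_{\rho,\fp}=N_\fp\cap U^\rho$, and the same holds for $N'$ and for the mirror sequences. On the part of $U$ where the first and last slots are both moving, $\gamma$ and $\bar\gamma$ thus both carry $N'_\fp$ onto $N_\fp$. Hence $\gamma(s)/\bar\gamma(s')$ is a unit at $\fP$ for any two distinct moving slots $s,s'$.

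There are at least four moving slots, so the valuation $v$ of $\gamma(s)$ at $\fP$ does not depend on $s$. Therefore $S_{\rho,\fp}=\fp^vS'_{\rho,\fp}$ for all $\rho$, and $N_\fp=\fp^vN'_\fp$.

\medskip\noindent\textbf{3) After scaling, $S_\rho=S_\rho'$.}
Since $R$ is factorial, we can scale $N'$ so that $N_\fp=N'_\fp$ for all $\fp$ of height one. For $\fp\ne\fp_\rho$ we have $S_{\rho,\fp}=N_\fp\cap U^\rho$.

At $\fp=\fp_\rho$ we have instead $S_{\rho,\fp}=t_1e_\rho N_\fp$. Indeed, the first contains the second, and both have colength $(m-1)!$ in $e_\rho N_\fp$. For the first this is the rank of $Q_\rho$. For the second it follows from $\det t_1=\pm(\prod_{\tau_a=\rho}z_a^2)^{(m-1)!}$.

So $S_\rho$ and $S'_\rho$ agree in codimension one. As $R_{d'}[[z]]$ is normal, $\gamma_\rho$ is a unit, and $S_\rho=S'_\rho$. In particular $N\cap N'$ has finite colength in $N$ and in $N'$, and $e_\rho N=e_\rho N'$ if $\rho$ is not distinguished.

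\medskip\noindent\textbf{4) Distinguished $\rho$ with $d_\rho$ odd.}
Here $Q_\rho$ and $Q'_\rho$ are isomorphic lattices in the absolutely simple module $e_\rho U/U^\rho$, hence homothetic. They agree in codimension one, so they are equal. Given $v\in e_\rho N$, choose $v'\in e_\rho N'$ with $v-v'\in U^\rho$. A power of the maximal ideal sends $v-v'$ into $N\cap U^\rho=S_\rho$. If $S_\rho\ne0$, it has depth at least two, since $z$ and any non-zero non-unit of $R_{d'}$ form a regular sequence on it. So $v-v'\in S_\rho$, and $v\in N'$. By symmetry $e_\rho N=e_\rho N'$.

\medskip\noindent\textbf{5) Distinguished $\rho$ with $d_\rho$ even.}
Here $Q_\rho$ and $Q'_\rho$ are submodules of $t_1^{-1}S_\rho/S_\rho\simeq S_\rho/zS_\rho$, which is torsion-free of rank $(m-1)!$ over $R_{d-\rho}$. They are isomorphic, so $Q_\rho=\beta Q_\rho'$ with $\beta\in\Frac(R_{d-\rho})^*$. The modules $(N+N')/N$ and $(N+N')/N'$ are killed by $t_1$. By Lemma \ref{t1}, $N$ and $N'$ agree at the words beginning with $\rho,\rho$. Hence $\beta$ is a unit, and $e_\rho N=e_\rho N'$.

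We conclude that $N=N'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bridge}]
By Propositions \ref{sys} and \ref{uniq}, it remains to treat $d=\rho\nu^{-1/2}+\rho\nu^{1/2}$. By Lemma \ref{tf}, in any system the two components of $N_d$ are free of rank one over $\C[[z_1]]$, and $\partial_1^2=\pm2z_1$. So there are two possible isomorphism classes, according to which component generates $N_d$.

The module $M_d$ is generated by the component of the word $(\rho\nu^{-1/2},\rho\nu^{1/2})$ exactly when $[-\frac12,\frac12]_\rho$ is distinguished. By (\ref{St}), this means $\varepsilon(\rho)=-1$.

On the other side $X$ is a line. This word gives the constant sheaf, and the other word gives the skyscraper sheaf at $0$. If $\varepsilon(\rho)=-1$, then $X^\theta=X$, and $M'_d$ is generated by the component of the constant sheaf. If $\varepsilon(\rho)=1$, then $X^\theta=0$, and $M_d'$ is generated by that of the skyscraper sheaf. So $M_d\simeq M_d'$ in both cases.
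\end{proof}

\end{document}
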